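\documentclass{article}
\usepackage{enumerate}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}
\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\ida}{\mathfrak{a}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\rd}{rd}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\Reg}{Reg}

\begin{document}

\title{Points of bounded height and root discriminants in fields with bounded local degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}
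\maketitle

\begin{abstract}
Bombieri and Zannier asked whether a field of algebraic numbers with uniformly bounded local degrees has only finitely many elements of bounded height. We prove a subexponential form of this statement for all such fields: a number field of degree $n$ with local degrees at most $b$ has $\exp(o(n))$ elements of height at most $T$. We show that only finitely many number fields, of any degree and not necessarily Galois, have bounded local degrees and bounded root discriminant, and we deduce the Brauer--Siegel theorem for number fields with bounded local degrees. The proofs rest on an extension to permutation groups of the solution of the Restricted Burnside Problem: a transitive group of bounded exponent has bounded degree, provided that the sizes of the supports of its generators add up to a bounded multiple of the degree. The question of Bombieri and Zannier itself remains open.
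\end{abstract}

\section*{Introduction}
We consider three finiteness properties that an algebraic extension $K$ of $\Q$ may have.

The first is the Northcott property: for every $T$, only finitely many elements of $K$ have absolute logarithmic Weil height at most $T$.

The second is that, for every $T$, the number of such elements in a subfield of $K$ of degree $n$ grows less than exponentially with $n$.

The third is that $K$ contains only finitely many number fields of bounded root discriminant. Here the root discriminant of $F$ is $\rd(F)=D_F^{1/[F:\Q]}$, where $D_F$ is the absolute value of the discriminant. Each property implies the next (Remark \ref{implications}), and infinite class field towers have none of them.

Bombieri and Zannier \cite{BZ} proved the Northcott property for abelian extensions of finite exponent of a number field. They asked whether it holds for the compositum $\Q^{(d)}$ of all number fields of degree at most $d$, and more generally for every field with uniformly bounded local degrees. Checcoli \cite{Che} showed that a Galois extension has uniformly bounded local degrees exactly when its group has finite exponent. Widmer's criteria \cite{Wid1,Wid2} give many non-abelian fields with the Northcott property, and further results are in \cite{CW,MTWY,Kala}. A complete solution was announced in \cite{Cas}, but the later papers \cite{MTWY,Kala} record the question as open, even for $\Q^{(3)}$.

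We prove that the second and third properties hold for every field with uniformly bounded local degrees. For an integer $b\geq 2$, let $\mathcal{F}_b$ be the set of number fields $F$ such that, for all but finitely many primes $p$, every completion of $F$ above $p$ has degree at most $b$ over $\Q_p$. The exceptional primes may depend on $F$. We write $h$ for the height, and $\cl(F)$ and $\Reg(F)$ for the class number and the regulator.

\begin{maintheorem}\label{main}
Let $b\geq 2$. Then:
\begin{enumerate}[(1)]
\item for every $R$, only finitely many $F\in\mathcal{F}_b$ satisfy $\rd(F)\leq R$;
\item for all $T,\varepsilon>0$ there is a constant $C=C(b,T,\varepsilon)$ such that
$$\#\{\alpha\in F: h(\alpha)\leq T\}\leq C\exp(\varepsilon[F:\Q])\qquad\text{for all }F\in\mathcal{F}_b;$$
\item $\log(\cl(F)\Reg(F))\sim\log\sqrt{D_F}$ as $D_F\to\infty$ with $F\in\mathcal{F}_b$. Moreover, for every $A$, only finitely many CM fields $F\in\mathcal{F}_b$ satisfy $\cl(F)\leq A^{[F:\Q]}$.
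\end{enumerate}
\end{maintheorem}

A positive answer to the question of Bombieri and Zannier is equivalent to (2) with $\varepsilon=0$, and we do not obtain this. For an arbitrary field of degree $n\geq 2$, Loher and Masser \cite{LM} bound the same quantity by $O(n\log n\exp(2Tn))$. To our knowledge (2) is new already for the subfields of $\Q^{(3)}$.

Two earlier results are close to (1). Leshin \cite{Les} proved finiteness for solvable Galois extensions of bounded derived length and bounded root discriminant. Castillo \cite{Cas} observed that an extension of finite exponent with finitely many ramified primes is finite, which also follows from work of Segal \cite{Seg} (see \cite[Proposition 2.1]{Kala}). The latter result gives (1) for Galois fields, since a prime $p$ that ramifies in a Galois field contributes at least $\sqrt p$ to its root discriminant.

In a general field of $\mathcal{F}_b$, an inertia group may move an arbitrarily small proportion of the embeddings. Induction on the derived length is not available either: by a theorem of Razmyslov, finite groups of exponent $4$, or of exponent $5$, have unbounded derived length (see \cite{VL}). We overcome this with a result on groups of finite exponent, which has the following finite form. The support of a permutation is the set of points it moves.

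\begin{maintheorem}\label{burnside}
Let a transitive permutation group of degree $n$ and exponent dividing $b$ be generated by permutations $g_1,\ldots,g_r$ with
$$|\supp g_1|+\cdots+|\supp g_r|\leq Cn.$$
Then $n$ is bounded in terms of $b$ and $C$.
\end{maintheorem}

The number $r$ of generators is not restricted. For regular permutation groups the statement is precisely the solution of the Restricted Burnside Problem, which we use in the proof.

The paper is organized as follows.

Section \ref{fields} recalls the link between local degrees and exponents, and expresses the root discriminant of a field in terms of its embeddings.

Section \ref{groups} contains the group theory. We prove a finiteness result for modules over groups of prime power exponent, and deduce from it a structure theorem for transitive actions and Theorem \ref{burnside}.

In Section \ref{proofs} we prove Theorem \ref{main}. To pass from (1) to (2), we build from exponentially many points of bounded height a nonzero determinant which is highly divisible by the ramified primes.

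Section \ref{examples} gives examples that show the limits of these results.

\section{Number fields with bounded local degrees}\label{fields}
In this section we place all the fields of $\mathcal{F}_b$ in one Galois extension of finite exponent, and we collect the facts on discriminants needed later.

\subsection{The field $\Omega$}
We quote two theorems. Both depend on the classification of finite simple groups.

\begin{theorem}[Hall--Higman, Zelmanov; see \cite{VL}]\label{zelmanov}
The order of a finite group is bounded in terms of its exponent and its number of generators.
\end{theorem}

\begin{theorem}[Wilson \cite{Wil}]\label{wilson}
A profinite group of finite exponent has a finite series of closed characteristic subgroups in which every factor is either a pro-$p$ group for some prime $p$, or a Cartesian product of isomorphic finite simple groups.
\end{theorem}

In particular there are only finitely many finite simple groups of a given exponent, as one sees by applying Theorem \ref{wilson} to their product.

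We fix $b\geq 2$ and denote by $\Omega$ the compositum of all finite Galois extensions of $\Q$ whose group has exponent dividing $b!$. The exponent of $\Gal(\Omega/\Q)$ also divides $b!$. By \cite[Theorem 1.2]{Che} there is an integer $B$, depending only on $b$, which bounds the local degrees of $\Omega$ at every prime.

\begin{lemma}\label{inomega}
Every $F\in\mathcal{F}_b$ is contained in $\Omega$.
\end{lemma}
\begin{proof}
We argue as in \cite{Che} and \cite[Corollary 1]{Kala}. By Chebotarev's theorem, each automorphism of the Galois closure of $F$ is a Frobenius element at infinitely many unramified primes. The lengths of its cycles on the embeddings of $F$ are the local degrees of $F$ at any of these primes. They are therefore at most $b$, and the order of the automorphism divides $b!$.
\end{proof}

The next statement is the result of \cite{Cas,Seg} mentioned in the introduction. We include a short proof.

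\begin{proposition}\label{finiteram}
For every finite set $\mathcal{P}$ of primes, the maximal subfield of $\Omega$ in which no prime outside $\mathcal{P}$ ramifies is a number field.
\end{proposition}
\begin{proof}
This subfield is Galois over $\Q$, and Theorem \ref{wilson} presents it as the top of a finite tower $\Q=K_0\subseteq\cdots\subseteq K_m$. Suppose that $K_{i-1}$ is a number field. By Hermite's theorem, $\Gal(K_i/K_{i-1})$ has finitely many open subgroups of each index. If it is a product of isomorphic simple groups, it is then finite. If it is a pro-$p$ group, it is finitely generated, hence finite by Theorem \ref{zelmanov}.
\end{proof}

\subsection{Discriminants and embeddings}
Let $E\subseteq F$ be number fields in $\Omega$, let $n=[F:E]$, and let $L$ be the Galois closure of $F/E$. The group $\Gal(L/E)$ acts faithfully and transitively on the set $X$ of the $n$ embeddings of $F$ in $L$ over $E$. We denote by $\mu(F/E)$ the least proportion of $X$ moved by a nontrivial element, with $\mu(E/E)=1$. We recall that $\rd(E)\leq\rd(F)$.

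\begin{lemma}\label{support}
If a prime of $E$ above $p$ ramifies in $F$, then
$$\log\rd(F)\geq\frac{\mu(F/E)\log p}{2[E:\Q]}.$$
\end{lemma}
\begin{proof}
Let $\mathfrak{p}$ be such a prime. A prime of $F$ above $\mathfrak{p}$, with ramification index $e$ and residue degree $f$, accounts for $f$ orbits of length $e$ of an inertia group on $X$. It contributes at least $f(e-1)$ to the exponent of $\mathfrak{p}$ in the discriminant of $F/E$. This exponent is therefore at least half the number of points moved by the inertia group. Hence $D_F\geq p^{\mu(F/E)n/2}$.
\end{proof}

We also need to distribute the discriminant among the pairs of embeddings. For a place $v$ of $L$, let $|\cdot|_v$ extend the usual absolute value of $\Q$, and put $d_v=[L_v:\Q_v]/[L:\Q]$.

\begin{definition}
For distinct $s,t\in X$, let $\ida_{s,t}$ be the ideal of $\mathcal{O}_L$ generated by the elements $s\gamma-t\gamma$ with $\gamma\in\mathcal{O}_F$. The \emph{weight} of the pair is
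$$w(s,t)=\frac{\log N(\ida_{s,t})}{[L:\Q]}=-\sum_{v\nmid\infty}d_v\log|\ida_{s,t}|_v.$$
We put $w(s,s)=0$, and $w(Y,Z)=\sum_{s\in Y,\,t\in Z}w(s,t)$ for $Y,Z\subseteq X$.
\end{definition}

The function $w$ is nonnegative, symmetric and invariant under $\Gal(L/E)$. Part (a) below is Hilbert's classical factorization of the different.

\begin{lemma}\label{weights}
Let $s\in X$ and let $v$ be a finite place of $L$. Then:
\begin{enumerate}[(a)]
\item $\sum_{t\in X}w(s,t)=\log\rd(F)-\log\rd(E)$;
\item fewer than $B$ embeddings $t\neq s$ satisfy $|\ida_{s,t}|_v<1$;
\item $|sz-tz|_v\leq|\ida_{s,t}|_v\max(1,|sz|_v)\max(1,|tz|_v)$ for all $z\in F$ and $t\neq s$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\mathfrak{P}$ be the prime of $F$ induced by $s$ and $v$, and let $\mathfrak{p}$ be the prime of $E$ below it. We have $|\ida_{s,t}|_v<1$ exactly when $t$ induces the same prime and agrees with $s$ on the maximal unramified subextension of $F_{\mathfrak{P}}/E_{\mathfrak{p}}$. There are $e(\mathfrak{P}|\mathfrak{p})-1$ such $t\neq s$, which gives (b).

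For these $t$ we have $|\ida_{s,t}|_v=|s\varpi-t\varpi|_v$, where $\varpi$ is a uniformizer at $\mathfrak{P}$. The product of the differences $s\varpi-t\varpi$ generates the image under $s$ of the local different. Thus $\prod_{t\neq s}\ida_{s,t}=s(\mathfrak{D}_{F/E})\mathcal{O}_L$, and (a) follows by taking norms.

Part (c) is clear if $|\ida_{s,t}|_v=1$. Otherwise, one of $z$ and $1/z$ has the form $\gamma/\gamma'$ with $\gamma,\gamma'\in\mathcal{O}_F$ and $\gamma'\notin\mathfrak{P}$, and we use that $s\gamma\, t\gamma'-t\gamma\, s\gamma'\in\ida_{s,t}$.
\end{proof}

\section{Groups of finite exponent}\label{groups}
Lemma \ref{support} is useful when nontrivial elements move many points. We show here that every infinite transitive action of a profinite group of finite exponent has an infinite quotient of this kind.

\subsection{Permutations with large support}
\begin{lemma}\label{mindeg}
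Let $\Gamma$ be a transitive permutation group on a finite set $X$, and let $N$ be a normal subgroup with $k$ orbits. Let $g\in\Gamma$ be nontrivial. If $N$ is abelian, then $g$ moves at least $|X|/(2k)$ points. If $N$ is a direct power of a non-abelian simple group $\Sigma$, then $g$ moves at least $|X|/(8k|\Sigma|)$ points.
\end{lemma}
\begin{proof}
Let $Y$ be an orbit of $N$ containing a point moved by $g$; then $|Y|=|X|/k$. We may assume that $g$ fixes a point of $Y$, so that $gY=Y$. From now on we restrict $g$ and $N$ to $Y$. Since $N$ is transitive on $Y$, and $g$ fixes some but not all points, $g$ does not centralize $N$.

If $N$ is abelian, it is regular on $Y$. The fixed points of $g$ then correspond to the proper subgroup of $N$ centralized by $g$, so $g$ moves at least half of $Y$.

In the other case $N=\Sigma_1\times\cdots\times\Sigma_r$ with $\Sigma_i\simeq\Sigma$. Choose $a\in N$ with $[g,a]\neq 1$, and then $a'$ in some $\Sigma_i$ with $u=[[g,a],a']\neq 1$. We have $u\in\Sigma_i$ and $|\supp u|\leq 4|\supp g|$. Every element of $\Sigma_i$ is a product of at most $|\Sigma|$ conjugates of $u$, so it moves at most $4|\Sigma||\supp g|$ points. On the other hand, $\Sigma_i$ is a nontrivial normal subgroup of a transitive group, so it has at most $|Y|/2$ orbits. By the orbit counting lemma, one of its elements moves at least $|Y|/2$ points.
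\end{proof}

\begin{corollary}\label{primitive}
In a finite primitive permutation group, the proportion of points moved by a nontrivial element is at least a positive constant depending only on the exponent.
\end{corollary}
\begin{proof}
A minimal normal subgroup is transitive. It is either abelian or a direct power of one of finitely many simple groups.
\end{proof}

\subsection{Modules over groups of prime power exponent}
The following proposition is the key step. The group in it need not be finitely generated.

\begin{proposition}\label{module}
Let $q>1$ be a power of a prime $p$, let $\Gamma$ be a group of exponent dividing $q$, and let $I$ be the augmentation ideal of $\F_p[\Gamma]$. Let $V=V_0\supseteq V_1\supseteq\cdots$ be $\F_p[\Gamma]$-modules such that, for all $j$, the quotient $V/V_j$ is finite and $V_{j+1}=IV_j+V_{j+2}$. Then $V_j=V_{j+1}$ for all large $j$.
\end{proposition}

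The first step of the proof is the classical linearization of the law $g^q=1$ (see \cite{VL}). The last step is in the spirit of Ab\'ert's method \cite{Abe} for excluding laws in permutation groups.

\begin{proof}
Put $M_j=V_j/V_{j+1}$ and $M=\bigoplus_j M_j$. If $g\in\Gamma$ and $g-1\in I^d$, then $g-1$ induces an endomorphism $\partial_d(g)$ of $M$ that raises degrees by $d$. The endomorphisms $\partial_1(g)$ form a vector space $\mathcal{L}$, and $\mathcal{L}M_j$ spans $M_{j+1}$. The identity
$$g^{-1}g'^{-1}gg'-1=g^{-1}g'^{-1}\bigl((g-1)(g'-1)-(g'-1)(g-1)\bigr)$$
shows that $[\partial_d(g),\partial_1(g')]=\partial_{d+1}([g,g'])$. By a \emph{commutator} we mean an operator $[\ldots[[x,a_1],a_2],\ldots,a_t]$ with $t\geq 0$ and $x,a_1,\ldots,a_t\in\mathcal{L}$. Such an operator has the form $\partial_{t+1}(g)$.

\medskip
\emph{Step 1. Any commutators $y_1,\ldots,y_q$ satisfy}
\begin{equation}\label{identity}
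\sum_{\sigma\in S_q}y_{\sigma(q)}\cdots y_{\sigma(1)}=0.
\end{equation}
Write $y_i=\partial_{d_i}(g_i)$ and $u_i=g_i-1$. For $J\subseteq\{1,\ldots,q\}$, let $g_J$ be the product of the $g_i$ with $i\in J$, in increasing order. In $\F_p[\Gamma]$ we have $(g_J-1)^q=g_J^q-1=0$. Expand
$$\sum_J(-1)^{q-|J|}(g_J-1)^q=0$$
in monomials in the $u_i$. By inclusion and exclusion, only monomials containing every $u_i$ remain. Those of length $q$ are the products $u_{\sigma(q)}\cdots u_{\sigma(1)}$, each occurring once. The others lie in $I^{d_1+\cdots+d_q+1}$. This proves (\ref{identity}).

\medskip
Suppose now that the proposition is false, so that $M_j\neq 0$ for all $j$. By a submodule of $M$, or of a quotient of $M$, we mean a graded subspace stable under $\mathcal{L}$. Consider the submodules $M'$ with $M'_j\neq M_j$ for all $j$. Since each $M_j$ is finite, the union of a chain of such submodules is again one. Take a maximal one and put $W=M/M'$. Then every $W_j$ is nonzero, and every nonzero submodule of $W$ contains $W_j$ for all large $j$.

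\medskip
\emph{Step 2. The image of $\mathcal{L}$ in $\mathrm{End}(W)$ is infinite.}

Otherwise it is spanned by the images of $\partial_1(g_1),\ldots,\partial_1(g_m)$ for some $g_i\in\Gamma$. By Theorem \ref{zelmanov} there is an $r$ such that $g_1,\ldots,g_m$ generate, on every $V/V_j$, a $p$-group of order at most $r$. The augmentation ideal of such a group is nilpotent and has dimension less than $r$, so its $r$-th power is zero. Hence every product of $r$ of the operators $\partial_1(g_i)$ vanishes. This gives $W_r=0$, a contradiction.

\medskip
\emph{Step 3. For every nonzero $\xi\in W_d$ there is a commutator $y$ such that $y\xi\neq 0$ and $yW_i=0$ for all $i<d$.}

Choose $j_0\geq d$ such that the submodule generated by $\xi$ contains $W_j$ for all $j\geq j_0$. The spaces $W_i$ are finite, so by Step 2 some $x\in\mathcal{L}$ is nonzero on $W$ and zero on $W_0,\ldots,W_{j_0}$. Let $j>j_0$ be the least integer with $xW_j\neq 0$, and put $t=j-d$. The vectors $a_1\cdots a_t\xi$ with $a_1,\ldots,a_t\in\mathcal{L}$ span $W_j$, so we can choose one with $xa_1\cdots a_t\xi\neq 0$. Put
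$$y=[\ldots[[x,a_1],a_2],\ldots,a_t].$$
Then $y$ is the sum of $xa_1\cdots a_t$ and of terms with fewer than $t$ factors to the right of $x$. The latter terms vanish on $W_i$ for $i\leq d$, because in them $x$ is applied in degree less than $j$. For the same reason the first term vanishes on $W_i$ for $i<d$. So $y$ has the required properties.

\medskip
\emph{Step 4.} Start from a nonzero $\xi_0\in W_0$. By Step 3 we choose successively commutators $y_1,\ldots,y_q$ such that $\xi_i=y_i\xi_{i-1}$ is nonzero and $y_i$ vanishes in all degrees below that of $\xi_{i-1}$. The degrees of the $\xi_i$ increase strictly.

Let $\sigma\in S_q$ be different from the identity, and let $k$ be the least index with $\sigma(k)\neq k$. Then $\sigma(k)>k$, so
$$y_{\sigma(k)}\cdots y_{\sigma(1)}\xi_0=y_{\sigma(k)}\xi_{k-1}=0.$$
The left side of (\ref{identity}) therefore sends $\xi_0$ to $\xi_q\neq 0$, a contradiction.
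\end{proof}

For a profinite group $P$ we denote by $\gamma_j(P)$ the closed lower central series, with $\gamma_1(P)=P$.

\begin{corollary}\label{prop}
Let $P$ be a pro-$p$ group of finite exponent and $Q$ a closed subgroup. If $Q\gamma_j(P)$ is open for every $j$, then $Q$ is open.
\end{corollary}
\begin{proof}
Let $V=\varprojlim\F_p[P/QU]$, where $U$ runs over the open normal subgroups of $P$. Let $I$ be the augmentation ideal of $\F_p[P]$, and let $V_j$ be the closure of $I^jV$. Since $I$ acts nilpotently on each $\F_p[P/QU]$, we have $\bigcap_jV_j=0$.

For $j\geq 1$ the group $\gamma_j(P)$ acts trivially on $V/V_j$. So $V/V_j$ is topologically spanned by the orbit of a vector fixed by the open subgroup $Q\gamma_j(P)$. Hence $V/V_j$ is finite and $V_j$ is open. The subspace $IV_j+V_{j+2}$ of $V_{j+1}$ is open, hence closed, and it contains $I^{j+1}V$. It is therefore equal to $V_{j+1}$.

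Proposition \ref{module} now gives $V_j=0$ for large $j$. Thus $V$ is finite, the indices $[P:QU]$ are bounded, and $Q$ is open.
\end{proof}

\subsection{Transitive actions}
\begin{theorem}\label{structure}
Let $G$ be a profinite group of finite exponent and $H$ a closed subgroup of infinite index. There exist a closed subgroup $H'\supseteq H$ of infinite index and a constant $c>0$ with the following property. For every open subgroup $U\supseteq H'$, each element of $G$ either acts trivially on $G/U$ or moves at least $c[G:U]$ points.
\end{theorem}
\begin{proof}
We first find closed normal subgroups $N'\subseteq N$ of $G$ such that $HN$ is open, $HN'$ is not, and $N/N'$ is abelian or a product of isomorphic non-abelian simple groups.

In the series of Theorem \ref{wilson} there are consecutive terms $G'\subseteq G''$ such that $HG''$ is open and $HG'$ is not. These will do unless $P=G''/G'$ is a pro-$p$ group. In that case we divide by $G'$, so we may assume $G'=1$, and we put $Q=H\cap P$. For a closed normal subgroup $A$ of $G$ contained in $P$ we have $[HP:HA]=[P:QA]$. Thus $HA$ is open in $G$ exactly when $QA$ is open in $P$. In particular $Q$ is not open in $P$. By Corollary \ref{prop} there is a $j$ such that $Q\gamma_j(P)$ is open in $P$ and $Q\gamma_{j+1}(P)$ is not. We take $N=\gamma_j(P)$ and $N'=\gamma_{j+1}(P)$.

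Now put $H'=HN'$. If $U\supseteq H'$ is open, then $N$ acts on $G/U$ through a finite continuous quotient of $N/N'$, with at most $[G:HN]$ orbits. Lemma \ref{mindeg} gives a constant $c$ independent of $U$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{burnside}]
For a group as in the statement, acting on $X$, choose a maximal chain of block systems
$$X=X_\ell\to X_{\ell-1}\to\cdots\to X_0,\qquad |X_0|=1.$$
Number the nontrivial generators in the order of the first level on which they act nontrivially, and continue the sequence with identity elements. The proportion of points moved by an element cannot increase on passing to a quotient. So on each $X_i$ the proportions moved by the $g_k$ add up to at most $C$.

Let $r_i$ be the number of generators acting nontrivially on $X_i$. A generator which is trivial on $X_{i-1}$ but not on $X_i$ acts nontrivially on some fibre of $X_i\to X_{i-1}$, and the stabilizer of this fibre is primitive on it. By Corollary \ref{primitive}, the generator moves a proportion at least $c_0/|X_{i-1}|$ of $X_i$, where $c_0>0$ depends only on $b$. Hence $r_i\leq r_{i-1}+C|X_{i-1}|/c_0$. By Theorem \ref{zelmanov} and induction, $r_i$ and $|X_i|$ are bounded in terms of $i$, $b$ and $C$. For each $i$ there are therefore only finitely many possibilities, up to isomorphism, for the chain $X_i\to\cdots\to X_0$ together with the action of $g_1,g_2,\ldots$

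Suppose that $n$ is unbounded. Then so is $\ell$, and K\"onig's lemma gives an infinite chain with an action of elements $g_1,g_2,\ldots$, all of whose truncations are of the above kind. Let $G$ be the profinite group they generate in the automorphism group of the chain, and let $H$ be the stabilizer of a point of $\varprojlim X_i$. Take $H'$ and $c$ from Theorem \ref{structure}. If $U\supseteq H'$ is open, then $G/U$ is a quotient of some $X_i$. So at most $C/c$ of the $g_k$ act nontrivially on it, and Theorem \ref{zelmanov} bounds $[G:U]$ independently of $U$. This is impossible, because $H'$ has infinite index.
\end{proof}

\begin{remark}
For a connected cover of the Riemann sphere of degree $n$ and genus $g$, the Riemann--Hurwitz formula bounds the sum of the sizes of the supports of the branch cycles by $4(g-1+n)$. Theorem \ref{burnside} thus shows that $g/n\to\infty$ as $n\to\infty$ for covers whose monodromy group has bounded exponent, whatever the branch points are.
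\end{remark}

\section{The main theorem}\label{proofs}
We now prove Theorem \ref{main}, one part at a time. By Lemma \ref{inomega} we can work inside $\Omega$.

\begin{remark}\label{implications}
By van der Corput's form of Minkowski's theorem, a number field $F$ of degree $n$ has at least $2^n$ integers all of whose conjugates have modulus at most $2\sqrt{\rd(F)}$. Together with Hermite's theorem, this shows that the second property of the introduction implies the third. The first clearly implies the second. Our proof goes in the opposite direction, from (1) to (2).
\end{remark}

\subsection{Proof of (1)}
Let $\mathcal{S}$ be the set of number fields $F\subseteq\Omega$ with $\rd(F)\leq R$. It is closed under taking subfields. We prove that it is finite.

Fix $E\in\mathcal{S}$, and let $F\in\mathcal{S}$ be a minimal proper extension of $E$. The Galois action on the embeddings of $F$ over $E$ is primitive, so Corollary \ref{primitive} bounds $\mu(F/E)$ from below in terms of $b$. By Lemma \ref{support}, the primes that ramify in $F$ belong to a finite set depending only on $E$, $b$ and $R$. By Proposition \ref{finiteram} there are only finitely many such $F$.

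Suppose that $\mathcal{S}$ is infinite. If $E$ lies in infinitely many members of $\mathcal{S}$, then so does one of its finitely many minimal proper extensions in $\mathcal{S}$. Starting from $\Q$, we obtain an infinite increasing chain in $\mathcal{S}$. Its union $K$ has infinite degree, and all number fields in $K$ belong to $\mathcal{S}$.

We apply Theorem \ref{structure} to $G=\Gal(\Omega/\Q)$ and $H=\Gal(\Omega/K)$. The fixed field $K'\subseteq K$ of $H'$ has infinite degree, and $\mu(F/\Q)\geq c$ for every number field $F\subseteq K'$. By Lemma \ref{support}, every prime that ramifies in $K'$ is at most $R^{2/c}$. This contradicts Proposition \ref{finiteram}. \qed

\subsection{Proof of (2)}
We begin with an inequality between weights and heights. Like the inequality of Silverman \cite{Sil} that underlies Widmer's criteria, it comes from the product formula applied to a determinant. Here the determinant involves many elements and is multilinear in their conjugates, and as a result the bound is linear in the number of conjugates.

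\begin{lemma}\label{determinant}
Let $E\subseteq F$, $X$ and $w$ be as in Section \ref{fields}, and let $S\subseteq X$ have $m$ elements. Suppose that $z_1,\ldots,z_{2^m}\in F$ have height at most $T$ and that
$$\Theta=\det\Bigl(\prod_{s\in I}sz_k\Bigr)_{1\leq k\leq 2^m,\ I\subseteq S}\neq 0.$$
Then $\sum_{\{s,t\}\subseteq S}w(s,t)\leq 8Bm(T+1)$.
\end{lemma}
\begin{proof}
For a place $v$ of $L$, put $\Pi_v=\prod_k\prod_{s\in S}\max(1,|sz_k|_v)$. Then $\sum_vd_v\log\Pi_v\leq 2^mmT$. If $v$ is archimedean, Hadamard's inequality gives
$$\log|\Theta|_v\leq\log\Pi_v+2^{m-1}m\log 2.$$

Let $v$ be finite. By Lemma \ref{weights}(b), the pairs $\{s,t\}\subseteq S$ with $|\ida_{s,t}|_v<1$ form a graph whose degrees are less than $B$. A greedy colouring divides its edges into at most $2B$ matchings. So there is a set $\mathcal{M}$ of disjoint pairs with
$$\sum_{\{s,t\}\in\mathcal{M}}\log|\ida_{s,t}|_v\leq\frac{1}{2B}\sum_{\{s,t\}\subseteq S}\log|\ida_{s,t}|_v.$$

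The $k$-th row of the matrix is the tensor product of the vectors $(1,sz_k)$ for $s\in S$. For each $\{s,t\}\in\mathcal{M}$ we replace the factor
$$(1,\ sz_k,\ tz_k,\ sz_k\,tz_k)\qquad\text{by}\qquad(1,\ sz_k,\ tz_k-sz_k,\ sz_k\,tz_k).$$
These column operations do not change $\Theta$. For a given pair, one quarter of the columns contain the factor $tz_k-sz_k$. Lemma \ref{weights}(c) and the ultrametric inequality now give
$$\log|\Theta|_v\leq\log\Pi_v+\frac{2^m}{4}\sum_{\{s,t\}\in\mathcal{M}}\log|\ida_{s,t}|_v.$$
We sum over all places, use the product formula and divide by $2^m$. This gives
$$0\leq mT+\frac{m\log 2}{2}-\frac{1}{8B}\sum_{\{s,t\}\subseteq S}w(s,t),$$
and the lemma follows.
\end{proof}

To produce a nonzero determinant we work at a prime above $2$. The decomposition groups of $\Omega/\Q$ above $2$ are finite and conjugate, so some open normal subgroup of $\Gal(\Omega/\Q)$ meets all of them trivially. From now on $E$ is its fixed field, and $\mathfrak{l}$ is a prime of $E$ above $2$. Then $\mathfrak{l}$ splits completely in $\Omega$.

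We fix an embedding $\Omega\hookrightarrow E_{\mathfrak{l}}$ over $E$. It gives a valuation $\ord$ on $\Omega$ with value group $\mathbb{Z}$ and finite residue field $\F_\kappa$. We also fix $\pi\in\mathcal{O}_E$ with $\ord\pi=1$.

Let $F\subseteq\Omega$ have degree $n$ over $E$. The valuations of $F$ above $\mathfrak{l}$ are the $n$ maps $\gamma\mapsto\ord(s\gamma)$ with $s\in X$. Since $h(\gamma)=h(1/\gamma)$, for all $\gamma\in F^*$ and $j\geq 1$ we have
\begin{equation}\label{liouville}
\frac{\#\{s\in X:\ord(s\gamma)\geq j\}}{n}\leq\frac{\lambda h(\gamma)}{j},\qquad\text{where }\lambda=\frac{[E:\Q]}{\log\kappa}.
\end{equation}

\begin{proposition}\label{generators}
Let $T,\varepsilon>0$. Only finitely many number fields $F$ with $E\subseteq F\subseteq\Omega$ contain at least $\exp(\varepsilon[F:E])$ elements $\beta$ with $F=E(\beta)$ and $h(\beta)\leq T$.
\end{proposition}
\begin{proof}
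Let $F$ be such a field. By Northcott's theorem we may assume that $n=[F:E]$ is large. We have shown that $\Omega$ contains finitely many number fields of bounded root discriminant, so it suffices to bound
$$\Delta=\log\rd(F)-\log\rd(E).$$
We assume $\Delta>0$. In this proof, \emph{constant} means independent of $F$.

If $x\in E_{\mathfrak{l}}$, then $x^\kappa-x+1$ is a unit when $x$ is integral, and has negative valuation otherwise. Let $\mathcal{A}$ be the set of the numbers $1/(\beta^\kappa-\beta+1)$, with $\beta$ as in the statement. For $n$ large we have $|\mathcal{A}|\geq\exp(\varepsilon n/2)$. The heights of the elements $\alpha\in\mathcal{A}$ are at most a constant $T_1$, and $\ord(s\alpha)\geq 0$ for all $s\in X$.

We call $S\subseteq X$ \emph{free of level} $i\geq 0$ if there are $\alpha_0\in\mathcal{A}$ and a subset $\mathcal{A}_S\subseteq\mathcal{A}$ with $2^{|S|}$ elements such that the numbers
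$$u_s(\alpha)=\pi^{-i}(s\alpha-s\alpha_0)\qquad(s\in S,\ \alpha\in\mathcal{A}_S)$$
have nonnegative valuation, and the matrix $\bigl(\prod_{s\in I}u_s(\alpha)\bigr)_{\alpha\in\mathcal{A}_S,\,I\subseteq S}$ is invertible modulo $\pi$.

\medskip
\emph{Step 1. For every $\delta>0$ there are constants $\delta'>0$ and $j$ such that every $Y\subseteq X$ with $|Y|\geq\delta n$ contains a free set of level less than $j$ with at least $\delta'n$ elements.}

Take an integer $j>\lambda(2T_1+\log 2)/\delta$. By (\ref{liouville}), applied to differences of elements of $\mathcal{A}$, the vectors $(s\alpha)_{s\in Y}$ with $\alpha\in\mathcal{A}$ are distinct modulo $\pi^j$. They are all congruent modulo $\pi^0$. So for some $i<j$, one of their classes modulo $\pi^i$ splits into at least $|\mathcal{A}|^{1/j}$ classes modulo $\pi^{i+1}$. Take $\alpha_0$ in this class. As $\alpha$ runs over the class, the reductions of the vectors $(u_s(\alpha))_{s\in Y}$ form a set $\mathcal{B}\subseteq\F_\kappa^Y$ with $|\mathcal{B}|\geq\exp(\varepsilon n/(2j))$.

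We now follow the algebraic proof of the Sauer--Shelah lemma (see \cite{ARS}). Fix a monomial order in the variables $x_s$, $s\in Y$. Call a monomial standard if, as a function on $\mathcal{B}$, it is not a linear combination of smaller monomials. The standard monomials form a basis of the functions $\mathcal{B}\to\F_\kappa$, their exponents are less than $\kappa$, and their divisors are standard. For a small enough constant $\delta'>0$ we have
$$\sum_{r\leq\delta'n}\binom{n}{r}\kappa^r<\exp(\varepsilon n/(2j)).$$
Hence some standard monomial involves a set $S$ of more than $\delta'n$ variables. The squarefree monomials in these variables are linearly independent on $\mathcal{B}$, so their matrix of values at $2^{|S|}$ suitable points is invertible. Thus $S$ is free of level $i$.

\medskip
\emph{Step 2. A disc that separates a fixed proportion of the weight.}

Fix one $\beta$ as in the statement, and a constant integer $J\geq 4\lambda(2T+\log 2)$. The reduction modulo $\pi^J$ divides $\mathbb{P}^1(E_{\mathfrak{l}})$ into at most $2\kappa^J$ discs. Each is defined by $\ord(x-c)\geq J$ or by $\ord(1/x-c)\geq J$, with $c$ in a fixed finite subset of $\mathcal{O}_E$. We divide $X$ into cells according to the disc that contains $s\beta$.

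Let $s\neq t$. The elements $s\beta-t\beta$ and $1/s\beta-1/t\beta$ of $L$ are nonzero and have height at most $2T+\log 2$. By (\ref{liouville}) for the field $L$, the embeddings $gs$ and $gt$ lie in the same cell for at most half of the $g\in\Gal(L/E)$. Since $w$ is Galois invariant, the pairs lying in different cells carry at least half of the total weight. By Lemma \ref{weights}(a) this total is $w(X,X)=n\Delta$. So some cell $Z$ satisfies
$$w(Z,X\setminus Z)\geq\frac{n\Delta}{4\kappa^J}.$$
Replacing $\beta$ by $1/\beta$ if necessary, we have $Z=\{s:\ord(s\beta-c)\geq J\}$.

\medskip
\emph{Step 3. There are free sets $S_1\subseteq Z$ and $S_2\subseteq X\setminus Z$, with levels $i_1,i_2$ less than a constant $j$, such that $w(S_1,S_2)\geq\eta n\Delta$ for a constant $\eta>0$.}

Suppose that $Y_1,Y_2\subseteq X$ satisfy $w(Y_1,Y_2)\geq 2\delta n\Delta$. Since $w(\{s\},X)=\Delta$ for every $s$, the set
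$$Y=\{s\in Y_1:w(\{s\},Y_2)\geq\delta\Delta\}$$
has at least $\delta n$ elements. Step 1 gives a free set $S\subseteq Y$ with $w(S,Y_2)\geq\delta\delta'n\Delta$. We apply this first to $(Y_1,Y_2)=(Z,X\setminus Z)$, obtaining $S_1$, and then to $(Y_1,Y_2)=(X\setminus Z,S_1)$, obtaining $S_2$.

\medskip
\emph{Step 4. The determinant.}

Put
$$\theta=\left(\frac{(\beta-c)^2}{\pi^{2J-1}}\right)^{j}\in F.$$
Then $\ord(s\theta)\geq j$ for $s\in Z$, and $\ord(s\theta)\leq-j$ for $s\notin Z$. Let $S=S_1\cup S_2$, and consider the $2^{|S|}$ numbers
$$z=\alpha+\theta\alpha'\qquad(\alpha\in\mathcal{A}_{S_1},\ \alpha'\in\mathcal{A}_{S_2}).$$
Their heights are at most a constant $T_2$. Write $\alpha_0,u_s$ and $\alpha'_0,u'_s$ for the data attached to $S_1$ and $S_2$. Since $j>i_1,i_2$, we have the following congruences modulo $\pi$:
\begin{align*}
\pi^{-i_1}(sz-s\alpha_0)&\equiv u_s(\alpha)&&(s\in S_1),\\
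\pi^{-i_2}(sz/s\theta-s\alpha'_0)&\equiv u'_s(\alpha')&&(s\in S_2).
\end{align*}
Form the matrix of squarefree monomials in the left-hand sides, with rows indexed by $(\alpha,\alpha')$. Modulo $\pi$ it is the Kronecker product of two invertible matrices, so it is invertible. Each left-hand side is the image of $sz$ under an invertible affine map that depends only on $s$, and such substitutions preserve the space of multilinear polynomials. Hence the determinant $\Theta$ of Lemma \ref{determinant}, formed with the numbers $z$, is nonzero. That lemma gives
$$\eta n\Delta\leq w(S_1,S_2)\leq 8Bn(T_2+1),$$
so $\Delta$ is bounded.
\end{proof}

We can now prove (2). Let $F\in\mathcal{F}_b$ and $n=[EF:E]\leq[F:\Q]$. A subgroup of $\Gal(\Omega/E)$ containing $\Gal(\Omega/EF)$ is generated by the latter and at most $\log_2n$ of its cosets. So $EF/E$ has at most $n^{\log_2n}$ intermediate fields, and every element of $F$ generates one of them over $E$. By Northcott's theorem, the finitely many fields of Proposition \ref{generators} contain in all a finite number $C_0$ of elements of height at most $T$. Therefore
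$$\#\{\alpha\in F:h(\alpha)\leq T\}\leq C_0+n^{\log_2n}\exp(\varepsilon n).$$
Since $\varepsilon>0$ is arbitrary, (2) follows. \qed

\subsection{Proof of (3)}
Once (1) is known, we can follow the method of Stark \cite{Sta}. Let $F\neq\Q$ be in $\mathcal{F}_b$, let $n=[F:\Q]$, and let $\rho_F$ be the residue of $\zeta_F$ at $1$. By (1) we have $n=o(\log D_F)$. The class number formula gives
$$\log(\cl(F)\Reg(F))=\tfrac12\log D_F+\log\rho_F+O(n),$$
so we must show that $\log\rho_F=o(\log D_F)$. We use the following facts, valid for every number field $F\neq\Q$.
\begin{enumerate}[(i)]
\item For every $\varepsilon>0$ we have $\rho_F\leq c(\varepsilon)^nD_F^{\varepsilon}$. If $\frac12\leq\sigma<1$ and $\zeta_F(\sigma)\leq 0$, then $\rho_F\geq c^n(1-\sigma)D_F^{(\sigma-1)/2}$, with $c>0$ absolute \cite[Ch.~XVI]{Lan}.
\item The function $\zeta_F$ has at most one zero, counted with multiplicity, in the interval $I_F=[1-1/(4\log D_F),1)$ \cite[Lemma 3]{Sta}.
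\item Let $L\supseteq F$ be Galois over $\Q$. A real zero of $\zeta_F$ which is a simple zero of $\zeta_L$ is a zero of $\zeta_M$ for some $M\subseteq F$ with $[M:\Q]\leq 2$ \cite[Theorem 3]{Sta}.
\end{enumerate}

The upper bound for $\rho_F$ follows from (i). Let $\sigma$ be the zero of $\zeta_F$ in $I_F$ if there is one, and the left endpoint of $I_F$ otherwise. Then $\zeta_F(\sigma)\leq 0$, so by (i) it remains to show that $\log(1-\sigma)=o(\log D_F)$. We may assume that $\sigma$ is a zero.

Let $L$ be the Galois closure of $F$ over $\Q$. Its degree divides $n!$ and has no prime factor greater than $b$. The $p$-part of $n!$ is at most $p^{n/(p-1)}\leq 2^n$, so $[L:\Q]\leq 2^{bn}$. Since $\rd(L)\leq\rd(F)^n=D_F$, we get $\log D_L\leq 2^{bn}\log D_F$.

If $\sigma\notin I_L$, then $1-\sigma\geq 1/(2^{bn+2}\log D_F)$, which suffices. Suppose that $\sigma\in I_L$. The quotient $\zeta_L/\zeta_F$ is entire by the Aramata--Brauer theorem, so $\sigma$ is a zero of $\zeta_L$, and it is simple by (ii). By (iii) it is a zero of the zeta function of a subfield of $F$ of degree at most $2$, necessarily quadratic. Siegel's theorem then gives $1-\sigma\geq c'(\varepsilon)D_F^{-\varepsilon}$ for every $\varepsilon>0$. This proves the asymptotic formula.

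Finally let $F\in\mathcal{F}_b$ be a CM field with maximal real subfield $F^+$. We have $F^+\in\mathcal{F}_b$, $D_{F^+}^2\leq D_F$ and $\Reg(F)\leq 2^n\Reg(F^+)$. Hence
$$\log\cl(F)\geq\log\frac{\cl(F)\Reg(F)}{\cl(F^+)\Reg(F^+)}-n\log 2\geq\Bigl(\frac14-o(1)\Bigr)n\log\rd(F),$$
and the last assertion follows from (1). \qed

\section{Explicit constructions}\label{examples}
We close with examples that explain the form of the preceding statements.

\subsection{Inertia groups with small support}
Let $M$ be a multiquadratic field of degree $2^r$. By Chebotarev's theorem for the ray class field modulo $4$, there are infinitely many primes $\ell$ which are norms of principal prime ideals $(\gamma)$ of $M$ with $\gamma\equiv 1\pmod 4$. The field $F=M(\sqrt\gamma)$ belongs to $\mathcal{F}_4$, and its discriminant over $M$ is $(\gamma)$. Therefore
$$\rd(F)=\rd(M)\,\ell^{1/2^{r+1}}.$$
For $\ell$ unramified in $M$, an inertia group at $\ell$ moves only two of the $2^{r+1}$ embeddings of $F$. So $\mu(F/\Q)$ is not bounded away from zero on $\mathcal{F}_4$. This is why the proof of (1) passes to the subfield given by Theorem \ref{structure}.

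\subsection{A field with few subfields}
In a pro-$p$ extension of finite exponent, every subfield of infinite degree contains infinitely many fields of one and the same degree. Indeed, if $Q$ is closed and not open in $P$, Corollary \ref{prop} gives a $j$ such that $Q\gamma_j(P)$ is open and $Q\gamma_j(P)/Q\gamma_{j+1}(P)$ is infinite. This quotient is abelian of finite exponent, so it has infinitely many open subgroups of index $p$. The groups used in \cite{Che} show that the statement does not extend to all fields with uniformly bounded local degrees.

\begin{proposition}
There is an infinite extension $K/\Q$ with uniformly bounded local degrees such that $K\cap\Q^{(d)}$ is a number field for every $d$.
\end{proposition}
\begin{proof}
Let $p$ and $q$ be odd primes with $p\mid q-1$. Let $P_m$ be the extraspecial group of order $p^{2m+1}$ and exponent $p$, and let $W_m$ be its faithful irreducible module of dimension $p^m$ over $\F_q$ described in \cite[\S 2.2]{Che}. By Shafarevich's theorem, all direct powers of the solvable group $W_m\rtimes P_m$ are Galois groups over $\Q$. We can therefore choose linearly disjoint Galois fields $L_m$ with groups $W_m\rtimes P_m$. Let $F_m$ be the fixed field of $P_m$ in $L_m$, and let $K$ be the compositum of the $F_m$. The group $\prod_m(W_m\rtimes P_m)$ has exponent $pq$, so $K$ has uniformly bounded local degrees.

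The subfields of $K$ correspond to the closed submodules of $\prod_mW_m$ under $\prod_mP_m$. Suppose that such a submodule has a nonzero projection to $W_m$. Applying $g-1$ for a suitable $g\in P_m$, we see that it meets $W_m$ nontrivially, so it contains $W_m$. Hence every subfield of $K$ is a compositum of some of the $F_m$.

If $F_m\subseteq\Q^{(d)}$, then $L_m\subseteq\Q^{(d)}$. By \cite[\S 3.1]{Che}, the minimal normal subgroup $W_m$ of $\Gal(L_m/\Q)$ then has order at most $d!$. This happens for only finitely many $m$.
\end{proof}

\begin{remark}
The uniform bound on the local degrees in Theorem \ref{main} cannot be replaced by their finiteness. Take a $p$-class field tower that satisfies the Golod--Shafarevich criterion. By the cutting method of Hajir, Maire and Ramakrishna \cite{HMR}, its group remains infinite when a sufficiently high power of each Frobenius element is made trivial. The resulting field has finite local degrees at every prime and bounded root discriminant. By Remark \ref{implications}, it has none of the three properties of the introduction. The failure of the Northcott property for a field with finite local degrees at every prime was shown in \cite{CF}.
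\end{remark}

\end{document}
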